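\documentclass{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm,esint}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\mathrm i}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\diverg}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Branching sets in any dimension]{On the branching set of thin two-membrane and two-phase Bernoulli problems in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

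\begin{abstract}
We show that the branching set of a solution to a nonlinear thin two-membrane problem in $\R^d$ is $(d-2)$-rectifiable and has locally finite $(d-2)$-dimensional Minkowski content. This extends a planar theorem of Ferreri, Spolaor and Velichkov to every dimension. We also allow the two membranes to solve different analytic equations. As a consequence, the same optimal bound holds for the branch points of the two-phase Bernoulli problem, with constant or analytic weights.
\end{abstract}

\maketitle
\tableofcontents

\noindent{\footnotesize\textbf{AMS-Subject Classification}. 35R35, 35B60.}

\section{Introduction}

Let $d=n+1\ge2$ and $\alpha\in(0,1)$. We write $B_r^+=B_r\cap\{x_d>0\}$ and $B_r'=B_r\cap\{x_d=0\}$. A function $w\in C^{1,\alpha}(B_1^+\cup B_1')$ solves the thin obstacle problem with coefficients $A$ if $\diverg(A\nabla w)=0$ in $B_1^+$ and its trace $g$ and its \emph{flux} $\mu=-e_d\cdot A\nabla w$ satisfy
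\begin{equation}\label{e:sig}
g\ge0,\qquad \mu\ge0,\qquad g\mu=0\qquad\text{on }B_1'.
\end{equation}
The branching points are the points of the relative boundary of $\{g>0\}$. They belong to the closed set
\[
\cS:=\{x\in B_1'\ :\ g(x)=\mu(x)=0\}.
\]
We call a relatively closed set \emph{$(d-2)$-finite} if it is countably $(d-2)$-rectifiable and each of its compact subsets can be covered by $O(\eps^{2-d})$ balls of radius $\eps$, as $\eps\to0$. Such a set has locally finite $\mathcal H^{d-2}$ measure. For $d=2$ it is locally finite.

\begin{theorem}[Branching set in the thin obstacle problem]\label{t:linear}
Let $A\in C^{0,\alpha}(B_1^+\cup B_1')$ be symmetric and uniformly elliptic, with $|\nabla A|\le Cx_d^{\alpha-1}$. If $w\not\equiv0$ solves the thin obstacle problem with coefficients $A$, then $w$ vanishes to infinite order at no point of $B_1'$, and $\cS$ is $(d-2)$-finite.
\end{theorem}

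For $d=2$, Ferreri, Spolaor and Velichkov \cite{FSV1} proved the finiteness of the branching set for bounded measurable $A$, by a quasiconformal change of variables. For $d\ge3$ even interior unique continuation fails for H\"older coefficients \cite{Mi}. In higher dimension, rectifiability and Minkowski bounds for the branching set are due to Focardi and Spadaro \cite{FS} for $A=I$. Andreucci, Focardi and Spadaro \cite{AFS} treat Lipschitz coefficients, and the points of finite order for $W^{1,p}$ coefficients with $p>d$. The assumption of Theorem \ref{t:linear} is exactly what one has for the difference of two $C^{1,\alpha}$ solutions of a nonlinear equation.

\medskip

We turn to the two-membrane problem. For $i=1,2$, let $F_i$ be defined on a convex open subset of $\R^d$, with $D^2F_i>0$. Let $u_i\in C^{1,\alpha}(B_1^+\cup B_1')$ have gradient in that set and solve
\begin{equation}\label{e:membranes}
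\diverg\big(\nabla F_i(\nabla u_i)\big)=\mathcal R_i(x,u_i,\nabla u_i)\qquad\text{in }B_1^+.
\end{equation}
On $B_1'$ we set
\[
\mu_i=-e_d\cdot\nabla F_i(\nabla u_i),\qquad g=u_1-u_2,\qquad\mu=\mu_1-\mu_2,
\]
and we require \eqref{e:sig}. For a positive symmetric matrix $a$, let $Q(a)=(a_{dd}a_{jl}-a_{jd}a_{ld})_{j,l\le n}$. This quadratic form is the square of the Dirichlet-to-Neumann symbol of $\diverg(a\nabla\cdot)$. Our main theorem is the following.

\begin{theorem}[Branching set in the thin two-membrane problem]\label{t:membranes}
Let $u_1,u_2$ satisfy \eqref{e:membranes} and \eqref{e:sig}. Assume one of the following:
\begin{enumerate}[\rm(i)]
\item $F_1=F_2$ is of class $C^{2,1}$ and $\mathcal R_1=\mathcal R_2=0$;
\item $F_i$ and $\mathcal R_i$ are real analytic near the values of their arguments on $B_1^+\cup B_1'$, and for some $K\ge1$
\begin{equation}\label{e:compat}
|\mu_1|+|\mu_2|\le K\mu\ \text{ on }B_1',\qquad Q\big(D^2F_1(\nabla u_1)\big)=Q\big(D^2F_2(\nabla u_2)\big)\ \text{ on }\cS.
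\end{equation}
\end{enumerate}
Then either $\cS=B_1'$ or $\cS$ is $(d-2)$-finite. In both cases the branching set is $(d-2)$-finite.
\end{theorem}

Case (i) with $d=2$ and $F_1=F_2$ analytic gives \cite[Theorem 1.2]{FSV1}. Case (ii) is designed for the two-phase Bernoulli problem.

\medskip

Let $f_1\ge f_2$ be $C^{1,\alpha}$ functions from $B_1'$ to $(-1,1)$. All domains in the next two statements are taken inside $B_1'\times(-1,1)$. Let $\mathcal B$ be the graph of $f_1$ over the relative boundary of $\{f_1>f_2\}$.

\begin{theorem}[Branch points in the two-phase problem]\label{t:two-phase}
Let $\lambda_1,\lambda_2$ be positive real analytic functions on $B_1'\times(-1,1)$. Let $v_1$ and $v_2$ be positive harmonic functions in $\{x_d>f_1\}$ and $\{x_d<f_2\}$, respectively. Suppose that on the graph of $f_i$ we have $v_i=0$ and $|\nabla v_i|\ge\lambda_i$, with equality where $f_1>f_2$. Then $\mathcal B$ is $(d-2)$-finite.

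In particular, let $u$ be a local minimizer of
\[
\int|\nabla u|^2+\lambda_+^2|\{u>0\}|+\lambda_-^2|\{u<0\}|,\qquad\lambda_\pm>0\text{ constants},
\]
in an open subset of $\R^d$. Then its set of branch points
\[
\big\{x\in\partial\{u>0\}\cap\partial\{u<0\}\ :\ |B_r(x)\cap\{u=0\}|>0\text{ for all }r>0\big\}
\]
is $(d-2)$-finite.
\end{theorem}

The $C^{1,\alpha}$ regularity of the two free boundaries of a minimizer was proved by De Philippis, Spolaor and Velichkov \cite{DSV1}. In the plane and for constant weights, the branch points are locally finite by \cite{FSV3}; the symmetric case had been settled in \cite{DSV2}. The case of analytic weights is left open in \cite{FSV3}, even for $d=2$. For $d\ge3$, the closest result we know is \cite[Theorem 1.6]{FSV2}. It bounds the Hausdorff dimension by $d-2$, assuming that an analytic hypersurface separates the two phases.

\begin{theorem}[Branch points in one-sided problems]\label{t:one-sided}
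Let $v_i$ be positive and harmonic in $\{x_d>f_i\}$ and vanish on the graph of $f_i$, for $i=1,2$. Suppose that $|\nabla v_1|(x',f_1(x'))\ge|\nabla v_2|(x',f_2(x'))$, with equality where $f_1>f_2$. Then $\mathcal B$ is $(d-2)$-finite.
\end{theorem}

This covers both applications of \cite{FSV1}. It applies to the one-sided two-phase problem near its flat points \cite{FV}, after dividing each phase by its Bernoulli constant. It also applies to the one-phase problem near an analytic fixed boundary \cite{CS}, taking for $v_2$ the Cauchy--Kovalevskaya solution with $|\nabla v_2|=1$ on that boundary. For the second problem the dimension bound is \cite[Theorem 1.1]{FSV2}.

\medskip

The main difficulty is unique continuation in Theorem \ref{t:membranes}(ii). There $u_1-u_2$ solves no useful equation, and it need not vanish when $g\equiv\mu\equiv0$. The proof has three steps.
\begin{itemize}
\item If $g$ and $\mu$ vanish to infinite order at a point, they decay like $\exp(-r^{-\gamma})$. Here the sign of $\mu$ gives a sign to certain Taylor coefficients. This idea comes from the local Hopf lemma of Baouendi and Rothschild \cite{BR}; see also \cite{Be,FrS}.
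\item Such decay forces $g$ and $\mu$ to vanish near the point. We touch their mass from above by a concave barrier and compare each membrane with analytic solutions that depend on the scale. This produces a holomorphic function of one variable whose boundary values have a sign, and a contour integral gives a contradiction.
\item Near a point of finite order, $(g,\mu)$ is close at every scale to the Cauchy data of a solution of the harmonic thin obstacle problem. We then use the method of Naber and Valtorta \cite{NV}, in the spirit of \cite{DMSV,FS}.
\end{itemize}

\begin{remark}
The exponent $d-2$ is optimal, as shown by $\re(x_1+\ii x_d)^{3/2}$ and by cylinders over the planar examples of \cite{DSV2}. Analyticity cannot be replaced by smoothness in Theorems \ref{t:membranes}(ii) and \ref{t:two-phase}, by \cite[Theorem 1.2]{FSV3}. We do not obtain a higher-dimensional version of the quasiconformal equivalence of \cite{FSV1}, nor an expansion of the cusp at each branch point.
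\end{remark}

\section{Proof of Theorem \ref{t:linear}}\label{s:linear}

Throughout the paper $\beta=\alpha/2$, and to rescale $w$ by $r$ means to pass to $w(r\,\cdot)/r$. For a positive symmetric matrix $a$, define
\begin{equation}\label{e:T}
Ty=(Q(a)^{1/2}y',0)+y_d\,ae_d,\qquad\text{so that}\qquad TT^t=a_{dd}\,a.
\end{equation}
Take $x\in B_1'$ and $a=A(x)$. Then $w(x+Ty)$ solves the problem with coefficients $a_{dd}T^{-1}AT^{-t}$, which equal $I$ at the origin. Its trace and flux are $g(x+T_x\,\cdot)$ and $\mu(x+T_x\,\cdot)$, where $T_x:=Q(a)^{1/2}$. We call this the \emph{normalization at $x$}.

Since $g\mu=0$, test functions $\phi\,\theta(w)$ with $\theta(0)=0$ produce no boundary term. Hence $w$ satisfies the Caccioppoli inequality and the $L^1$--$L^\infty$ estimate also on balls that meet $B_1'$.

Let $\Gamma(x,y)$ be the Neumann function of $-\Delta$ in $\R^d_+$. For $|x|<|y|$ we have the Gegenbauer expansion $\Gamma=\sum_{l\ge0}\Gamma_l$. Here $\Gamma_l$ is $l$-homogeneous in $x$, and harmonic with zero flux in $y\ne0$. Apart from the logarithm $\Gamma_0$ when $d=2$,
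\begin{equation}\label{e:gegenbauer}
|\Gamma_l|+|y||\nabla_y\Gamma_l|\le (l+2)^C|x|^l|y|^{2-d-l}.
\end{equation}
For even $m\ge2$ and $y\in\R^n$,
\begin{equation}\label{e:gamma}
\fint_{\partial B_1'}\Gamma_m(\omega,y)\,d\omega=\gamma_m|y|^{2-d-m},\qquad\gamma_m\ge c/m.
\end{equation}
Indeed, $\gamma_m=1/(\pi m)$ if $n=1$. If $n\ge2$, Pizzetti's formula for the spherical means of $|x-y|^{1-n}$ gives $\gamma_{m}=c_d\prod_{j=1}^{m/2}\frac{(n+2j-3)(2j-1)}{(n+2j-2)\,2j}$.

\subsection{Unique continuation}

\begin{proposition}\label{p:sucp}
If $w$ vanishes to infinite order at a point of $B_1'$, then $w\equiv0$.
\end{proposition}

\begin{proof}
We normalize at the point.

\emph{Step 1. Exponential decay.} Rescale by a small $r$, so that $|w|\le1$ and $|A-I|\le Cr^\alpha|y|^\alpha$ in $B_2^+$. Let $\chi\ge0$ be a cutoff equal to $1$ on $B_1$ and supported in $B_{3/2}$. The function $v=\chi w$ satisfies
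\[
\int\nabla v\cdot\nabla\phi=\int_{\R^n}\chi\mu\phi+\int\big(e\cdot\nabla\phi-\phi\,A\nabla w\cdot\nabla\chi\big)=:\langle\phi\rangle,\qquad e=\chi(I-A)\nabla w+w\nabla\chi.
\]
Thus $v(x)=\langle\Gamma(x,\cdot)\rangle$. Since $v$ vanishes to infinite order, $\langle\Gamma_l(x,\cdot)\rangle=0$ for all $l$. For even $m\ge2$ consider the finite quantities
\[
I_m=\int|v||x|^{\alpha-d-m},\qquad J_m=\int_{B_1^+}|e||y|^{1-d-m}.
\]
Averaging $\langle\Gamma_m(\omega,\cdot)\rangle=0$ over $\omega\in\partial B_1'$ and using \eqref{e:gegenbauer} and \eqref{e:gamma}, we get
\[
\int\chi\mu|y|^{2-d-m}\le m^C(1+J_m).
\]
Let $\Gamma^m=\Gamma-\sum_{l<m}\Gamma_l$. For $|x|<(1-\frac1m)|y|$ we sum the tail of the series, and elsewhere we bound the terms of $\Gamma^m$ separately (grouping $\Gamma-\Gamma_0$ if $d=2$). Since $0<\alpha<1$, this gives
\[
\int\big(|\Gamma^m|+|y||\nabla_y\Gamma^m|\big)|x|^{\alpha-d-m}\,dx\le m^C|y|^{\alpha+2-d-m}.
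\]
As $v(x)=\langle\Gamma^m(x,\cdot)\rangle$ and $\mu\ge0$, we obtain $I_m\le m^C(1+J_m)$. On the other hand, the local estimates on balls of radius $|y|/(4m)$ give $J_m\le Cmr^\alpha(1+I_m)$. Hence $I_m\le m^C$ whenever $r^\alpha\le m^{-C}$, and then $\sup_{B_{1/4}^+}|v|\le m^C2^{-m}$. Taking for $m$ a small power of $1/r$, we find $\gamma>0$ such that the original function satisfies $|w(y)|\le\exp(-|y|^{-2\gamma})$ near $0$.

\emph{Step 2. A barrier.} Suppose $w\not\equiv0$. Since $A$ is locally Lipschitz in $B_1^+$, $w$ vanishes on no open set. So the maximum of $|w|\exp(k|y|^{-\gamma})$ on a small closed half-ball is attained at a radius $r>0$, and $r\to0$ as $k\to\infty$. Set $\tau=kr^{-\gamma}$, rescale by $r$ and multiply by a constant. Then $|w|\le\exp(-\tau|y|^{-\gamma})$ in $B_2^+$, with equality at a point of the unit sphere. Moreover $|A-I|=o(1)$ and $|\nabla A|\le o(1)\,y_d^{\alpha-1}$.

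Fix $\delta_1>0$ so small that $\phi_1=-|y|^{-\gamma}+\delta_1(|y|-1)^2$, as a function of $\log|y|$, has positive first and negative second derivative for $\frac12\le|y|\le\frac32$. For a fixed $0<\delta\ll\delta_1$ let
\[
\phi=\phi_1-\delta\Psi(y_d),\qquad\Psi(t)=\int_0^t\big(2+s^\alpha-(1+\tau s)^{-1/4}\big)\,ds,\qquad1\le\Psi'\le4.
\]
The maximum of $|w|e^{-\tau\phi}$ on this shell is at least $1$. Hence it is attained at a point $\bar y$ with $\big||\bar y|-1\big|\le\frac14$. Put $t=\bar y_d$. Along a subsequence, either $\tau t$ is bounded or $\tau t\to\infty$.

\emph{Step 3. The case of bounded $\tau t$.} By the local estimates, a subsequence of the functions $w((\bar y',0)+X/\tau)/w(\bar y)$, multiplied by the sign of $w(\bar y)$, converges weakly in $H^1_{\rm loc}$ to a harmonic function $W\not\equiv0$ on $\R^d_+$. Its trace and flux are nonnegative. For some $\ell\in\R^n\setminus\{0\}$, both $|W|$ and the local averages of $|\nabla W|$ are bounded by $Ce^{\ell\cdot X'-\delta X_d}$.

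Let $\Xi>0$ be a Schwartz function on $\R^n$ whose Fourier transform is supported in a small ball around $0$. The harmonic functions with Cauchy data $(\Xi e^{-\ell\cdot X'},0)$ and $(0,\Xi e^{-\ell\cdot X'})$ are superpositions of $e^{(\ii\xi-\ell)\cdot X'}\cos(\lambda X_d)$ and $e^{(\ii\xi-\ell)\cdot X'}\sin(\lambda X_d)/\lambda$. Here $\lambda^2=(\ii\xi-\ell)\cdot(\ii\xi-\ell)$, so we may assume $|\im\lambda|\le\delta/4$. These functions and their gradients are therefore bounded by $Ce^{-\ell\cdot X'+\delta X_d/2}(1+|X'|)^{-d}$. By Green's formula, the trace and the flux of $W$ have zero integral against $\Xi e^{-\ell\cdot X'}$. So both vanish and $W\equiv0$, a contradiction.

\emph{Step 4. The case $\tau':=\tau t\to\infty$.} For $|Y|\le\frac1{10}$ let
\[
\tilde w(Y)=\frac{w(\bar y+tY)}{w(\bar y)},\qquad\tilde\phi(Y)=\frac{\phi(\bar y+tY)-\phi(\bar y)}t,\qquad\theta=t^\alpha+(\tau')^{-1/4}.
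\]
Then $|\tilde w|\le e^{\tau'\tilde\phi}$, $c\le|\nabla\tilde\phi|\le C$ and $|D^2\tilde\phi|+|D^3\tilde\phi|\le C\theta$. The coefficients have Lipschitz constant $o(\theta)$ in $Y$. Let $\mathbf n$ be the direction of $\nabla\tilde\phi(0)$ and let $\xi\perp\mathbf n$ be a unit vector. By the concavity of $\phi_1$ and the bound $t\Psi''(t)\ge c\theta$,
\[
D^2\tilde\phi(0)[\xi,\xi]+D^2\tilde\phi(0)[\mathbf n,\mathbf n]\le-ct-c\,\delta\,\theta\,\mathbf n_d^2\le-c_\delta\theta.
\]
In the last inequality we used that $|\mathbf n_d|\ge c\delta$ when $t\le c\delta$.

Let $q$ be the second order Taylor polynomial of $\tilde\phi$ plus $c_\delta\theta|Y|^2/8$. In the variable $Z=\theta Y$, the weights $-\theta q(Z/\theta)$ lie in a compact family of polynomials satisfying H\"ormander's pseudoconvexity condition for $\Delta$ near $0$. In the same variable the coefficients extend to a fixed ball with $\|A-I\|_{C^{0,1}}=o(1)$. The Carleman estimate \cite[Theorem 8.3.1]{Ho}, with large parameter $\tau'/\theta$, therefore gives
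\[
\theta(\tau')^3\|e^{-\tau'q}v\|_{L^2}^2\le C\|e^{-\tau'q}\diverg(A\nabla v)\|_{L^2}^2
\]
for $v$ supported in a fixed ball $\{|Y|<c\}$. We may assume that $\tilde\phi\le q-c_\delta\theta|Y|^2/16$ there. Take $v=\chi\tilde w$, with $\chi=1$ near $0$. The right side is at most $(\tau')^Ce^{-c\theta\tau'}$, and $\theta\tau'\ge(\tau')^{3/4}$. The left side is at least $c(\tau')^{-d}$, because $\tilde w(0)=1$. This is a contradiction.
\end{proof}

\subsection{The frequency near a point of finite order}\label{ss:frequency}

Let $V\not\equiv0$ solve the harmonic thin obstacle problem, that is, the one with $A=I$. For $z\in\R^n$ let $H_V(z,\rho)^2$ be the mean of $V^2$ on the upper half of $\partial B_\rho(z)$. Almgren's frequency is $N_V=\rho\,\partial_\rho\log H_V$. We recall (see \cite[Chapter 9]{PSU}) that $V$ satisfies local $C^{1,1/2}$ estimates and that
\begin{equation}\label{e:almgren}
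\rho\,\partial_\rho N_V=2H_V^{-2}\fint_{\partial B_\rho(z)\cap\R^d_+}\big((X-z)\cdot\nabla V-N_VV\big)^2.
\end{equation}
In particular, bounded families of solutions are precompact in $C^1_{\rm loc}$.

Normalize at a point of $\cS$ and rescale, so that $w$ is defined in $B_8^+$ and $A$ is close to $I$ in $C^{0,\alpha}$. For $x\in\cS\cap B_1'$ set
\[
g_{x,r}=r^{-1}g(x+rT_x\,\cdot),\qquad\mu_{x,r}=\mu(x+rT_x\,\cdot),\qquad G(x,r)=r^{-d-1}\int_{B_r^+(x)}|w|.
\]
For $x,y\in\cS\cap B_1'$ we have
\begin{equation}\label{e:G}
\begin{gathered}
|T_x-I|\le\tfrac1{10},\qquad|T_x-T_y|\le C|x-y|^\alpha,\qquad G(x,r)\le Cr^\alpha,\\
G(y,s)\le(r/s)^{d+1}G(x,r)\quad\text{if }B_s(y)\subset B_r(x),\\
\limsup_{r\to0}r^{-m}G(0,r)=\infty\quad\text{for some }m.
\end{gathered}
\end{equation}
The last property is Proposition \ref{p:sucp}. We say that $(x,r)$ is \emph{$(m,M)$-tame} if
\[
r^m\le MG(x,r)\qquad\text{and}\qquad G(x,s)\le M(s/r)^mG(x,r)\quad\text{for }r\le s\le2.
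\]

\begin{lemma}\label{l:approx}
Let $(x,r)$ be $(m,M)$-tame, with $r\le r_1(m,M)$. There is a solution $V=V_{x,r}$ of the harmonic thin obstacle problem in $B_{40}^+$, Borel in $x$, with the following properties. We write $G=G(x,r)$, $H(x,r)=H_V(0,1)$ and $N(x,r)=N_V(0,1)$. The constant $C$ depends on $m,M$.
\begin{enumerate}[\rm(a)]
\item $\|V\|_{H^1}\le CG$, $H(x,r)\ge G/C$ and $N(x,r)\le C$.
\item $\big|\int(V-g_{x,r})\phi\big|+\big|\int(\partial_dV+\mu_{x,r})\phi\big|\le Cr^\beta G\|\phi\|_{C^1}$ for all $\phi\in C^1_c(B_{40}')$.
\item The ratio $G(x,r/2)/H(x,r)$ lies between two positive constants that depend only on $d$ and on an upper bound for $N(x,r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U$ be $w$, normalized at $x$ and rescaled by $r$. By tameness and the local estimates, for all $\phi$ vanishing on $\partial B_{40}$,
\begin{equation}\label{e:U}
\begin{gathered}
\int_{B_{40}^+}(\nabla U+e)\cdot\nabla\phi+e_0\phi=\int_{B_{40}'}\mu_{x,r}\phi,\qquad U=g_{x,r}\text{ on }B_{40}',\\
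\|U\|_{H^1}\le CG,\qquad\|e\|_{L^2}+\|e_0\|_{L^2}\le Cr^\beta G.
\end{gathered}
\end{equation}
Here $e=(A-I)\nabla U$ and $e_0=0$. Let $V$ solve the harmonic thin obstacle problem with $V=U$ on $\partial B_{40}$. Test \eqref{e:U} with $V-U$ and note that $\int\mu_{x,r}(V-U)\ge0$. Adding $\int\nabla V\cdot\nabla(U-V)\ge0$, we get $\|U-V\|_{H^1}\le Cr^\beta G$. This gives (b) and the first bound in (a). It also gives $G\le CH_V(0,3)$. So $N_V(0,3)\le C$, and the rest of (a) follows from monotonicity.

Finally, if $N_V(0,1)\le\Lambda$ and $\frac14\le\rho\le\frac34$, then both $\int_{B_\rho^+}|V|$ and $\int_{B_\rho'}(V-\partial_dV)$ are comparable to $H_V(0,1)$, with constants depending on $d$ and $\Lambda$. This follows from compactness and uniqueness for the Cauchy problem. It implies (c) for small $r$.
\end{proof}

\emph{The rest of this section uses only \eqref{e:G} and Lemma \ref{l:approx}.} This will allow us to apply it again in Section \ref{s:membranes}.

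Suppose that $(x,r)$ and $(y,\tau r)$ are both tame, with $y=x+rT_xz$, $|z|\le2$ and $\tau\le8$. The harmonic function $V_{y,\tau r}-\tau^{-1}V_{x,r}(z+\tau\,\cdot)$ is bounded by $C_\tau G(x,r)$ in $C^{1,1/2}(B_3^+)$. By (b) and \eqref{e:G}, its Cauchy data are $O(r^\beta G(x,r))$ when tested against $C^1$ functions. By interpolation and the H\"older stability of the Cauchy problem \cite{ARRV}, it is $O(r^{\beta'}G(x,r))$ in $C^1(B_2^+)$, for some $\beta'>0$. By (a) and compactness, $H_{V_{x,r}}(z,\tau)\ge c_\tau G(x,r)$. Therefore
\begin{equation}\label{e:compare}
|N(y,\tau r)-N_{V_{x,r}}(z,\tau)|\le C_\tau r^{\beta'}.
\end{equation}
For $y=x$ and $\tau=\frac12$ we obtain
\begin{equation}\label{e:step}
N(x,r/2)\le N(x,r)+Cr^{\beta'},\qquad H(x,r/2)\ge(1-Cr^{\beta'})\,2^{1-N(x,r)}H(x,r).
\end{equation}

\begin{lemma}\label{l:tame}
There are $r_*>0$, $m_1$ and $M_1$ such that $(x,r)$ is $(m_1,M_1)$-tame for all $x\in\cS_0:=\cS\cap\overline{B_{r_*}}$ and $r\le r_*$. Moreover $N(x,r)\ge1+\alpha-Cr^{\beta'}$.
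\end{lemma}

\begin{proof}
Let $m$ be as in \eqref{e:G}. There are arbitrarily small $r_*$ such that $r^{-m}G(0,r)$ attains its maximum over $[r_*,4]$ at $r_*$, and this maximum exceeds $1$. Then $(x,2r_*)$ is $(m,M_0)$-tame for all $x\in\cS_0$, with $M_0=M_0(m,d)$. So $N(x,2r_*)\le\Lambda-1$, with $\Lambda$ independent of $r_*$.

Let $s_j=2^{1-j}r_*$ and $m_1=\max\{m,\Lambda\}$. Suppose that $(x,s_l)$ is $(m_1,M_1)$-tame for $l\le j$. If $r_*$ is small in terms of $m_1,M_1$, then \eqref{e:step} gives $N(x,s_l)\le\Lambda$ for $l\le j$, and $H(x,s_{l+1})\ge2^{-\Lambda}H(x,s_l)$ for $l<j$. By Lemma \ref{l:approx}(c), and by (a) at the scale $s_0$,
\[
G(x,s_l)\le C(m,M_0)\,2^{\Lambda(j+1-l)}G(x,s_{j+1})\qquad\text{for }0\le l\le j+1.
\]
The constant does not depend on $M_1$. So the induction closes if $M_1$ is large in terms of $m$ and $M_0$. Increasing $M_1$, we cover the remaining radii.

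If the lower bound on $N$ failed, \eqref{e:step} would give $H(x,2^{-j}r)\ge c\,2^{-j\alpha'}$ for some $\alpha'<\alpha$ and all $j$. This contradicts $G(x,s)\le Cs^\alpha$.
\end{proof}

A \emph{blow-up} is a limit $V$ of $V_{x,r}/H(x,r)$ along a sequence with $x\in\cS_0$ and $r\to0$. Suppose that $z$, with $|z|\le2$, is a limit of points $T_x^{-1}(y-x)/r$ with $y\in\cS_0$. Then $N_V(z,\cdot)\ge1+\alpha$ by \eqref{e:compare}, so
\begin{equation}\label{e:persist}
V(z)=|\nabla V(z)|=0.
\end{equation}
This applies in particular to $z=0$. For a large constant $C_2$ define
\[
\Theta(x,r)=C_2r^{\beta'}+\sup\{N(x,s):s\in\mathbb Q,\ s\le r\},\qquad W(x,r)=\Theta(x,8r)-\Theta(x,r).
\]
The function $\Theta$ is bounded, Borel and nondecreasing in $r$. By \eqref{e:compare} and \eqref{e:step}, $\Theta=N+O(r^{\beta'})$ and
\begin{equation}\label{e:W}
W(y,r)\ge N_{V_{x,r}}(z,8)-N_{V_{x,r}}(z,1)+r^{\beta'}.
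\end{equation}

If $d=2$, we can conclude. Suppose that $y_j\to x$ in $\cS_0$ with $y_j\neq x$, and blow up at $x$ with radii $|y_j-x|$. The limit has constant frequency at $0$, so it is homogeneous. By \eqref{e:persist} its Cauchy data vanish on a segment, which is impossible. So $\cS_0$ is finite.

\subsection{Measure estimate and rectifiability}\label{ss:cover}

Let $p=d-2\ge1$. In this subsection all points belong to $\cS_0$ and all radii are small.

\begin{lemma}\label{l:planes}
\begin{enumerate}[\rm(a)]
\item For all $x,r$ there is an affine $p$-plane $P$ such that $\dist(y,P)^2\le Cr^2W(y,r)$ for all $y\in\cS_0\cap B_r(x)$.
\item For all $\delta,\rho>0$ there is $\delta'>0$ with the following property. If $r\le\delta'$ and $\Theta(x,r)\le E-\delta$, then the set
\[
\{y\in\cS_0\cap B_r(x)\ :\ E-\delta'<\Theta(y,\delta'r)\le\Theta(y,r)\le E\}
\]
lies within distance $\rho r$ of an affine $(p-1)$-plane.
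\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $V=V_{x,r}/H(x,r)$ and $\mathcal A=B_6^+\setminus B_5$. Integrating \eqref{e:almgren} over $1<\rho<8$ and using \eqref{e:W}, we get, for $y=x+rT_xz$,
\[
\int_{\mathcal A}\big((X-z)\cdot\nabla V-N_V(z,1)V\big)^2\le CW(y,r).
\]
Consider the quadratic form $q(\xi)=\min_{b\in\R}\int_{\mathcal A}(\xi\cdot\nabla V-bV)^2$ on $\R^n$. Subtracting the estimates for two points gives $q(z-z')\le C(W(y,r)+W(y',r))$.

The largest eigenvalue of $q$ is bounded below for small $r$. Otherwise some blow-up satisfies $\partial_jV=b_jV$ for all $j\le n$ in $\mathcal A$, and hence everywhere. By \eqref{e:persist} at $z=0$ its Cauchy data would vanish. So there is a unit vector $\xi$ with $|\xi\cdot(z-z')|^2\le C(W(y,r)+W(y',r))$. It remains to fix $y'$ with $W(y',r)\le2\inf_yW(y,r)$.

(b) If the claim fails, \eqref{e:compare} gives a blow-up $V$, a number $E$ and affinely independent points $z_0,\dots,z_p$ such that $N_V(z_j,\cdot)\equiv E$ on $(0,1)$ and $N_V(0,1)\le E-\delta$. By \eqref{e:almgren} and analyticity, $V$ is $E$-homogeneous about each $z_j$. So it is invariant along the $p$-plane $P$ through these points. If $0\notin P$, then \eqref{e:persist} forces the Cauchy data of $V$ to vanish on an open subset of $\R^n$. Hence $0\in P$ and $N_V(0,1)=E$, a contradiction.
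\end{proof}

For a measure $\nu$, let $D_\nu(y,s)=s^{-p-2}\inf_P\int_{B_s(y)}\dist(\cdot,P)^2d\nu$, where $P$ ranges over the affine $p$-planes. The discrete Reifenberg theorem \cite[Theorem 3.4]{NV} provides dimensional constants $\delta_0,C_R$ with the following property. Let $B_{s_y}(y)\subset B_{2t}(x)$ be disjoint balls and $\nu=\sum s_y^p\delta_y$. If
\begin{equation}\label{e:NV}
\int_{B_\tau(x')}\int_0^\tau D_\nu(y,s)\,\frac{ds}s\,d\nu(y)\le\delta_0\tau^p\qquad\text{for all }B_\tau(x')\subset B_{2t}(x),
\end{equation}
then $\nu(B_t(x))\le C_Rt^p$.

Fix $\eps>0$. A \emph{piece of size $r$ and level $E$} is a set $Y\subset\cS_0$ of diameter at most $r$ on which $\Theta(\cdot,10^4r)\le E$. Let $\mathcal C(E)<\infty$ be the least constant such that every piece of size $r\ge\eps$ and level $E$ is covered by $\mathcal C(E)(r/\eps)^p$ closed balls of radius $\eps$. We will bound $\mathcal C(E)$ independently of $\eps$.

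Given such a piece and a small $\delta>0$, define for $y\in Y$
\[
r_y=\max\big\{\eps,\ \sup\{s\le5r:\Theta(y,s)\le E-\delta\}\big\},\qquad s_y=r_y/10.
\]
By Vitali's lemma there is a finite set $Y'\subset Y$ such that the balls $B_{s_y}(y)$, $y\in Y'$, are disjoint and the balls $B_{r_y/2}(y)$ cover $Y$. If $r_y=5r$ for some $y$, we take $Y'=\{y\}$. We claim that
\begin{equation}\label{e:packing}
\sum_{y\in Y'}r_y^p\le C_3r^p,\qquad C_3=C_3(d).
\end{equation}

We may assume that all $r_y<5r$, so that $\Theta(y,s)>E-\delta$ for $s>r_y$. Let $\nu=\sum s_y^p\delta_y$, summed over a subset of $Y'$. We prove by induction on the size of the subset that $\nu(B_t(x))\le C_R(2t)^p$ for every ball containing at least two atoms. We may assume that $t\le2r$ and that $B_t(x)$ contains all the atoms. In any ball of radius $s$ with two atoms, all atoms satisfy $s_y\le2s$. Removing one of them and using the inductive hypothesis, we see that such a ball has measure at most $2^p(C_R+2)s^p$.

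Now $D_\nu(y,s)=0$ unless $B_s(y)$ contains two atoms. In that case Lemma \ref{l:planes}(a) gives
\[
D_\nu(y,s)\le Cs^{-p}\int_{B_s(y)}W(y',40s)\,\mathbf 1_{\{r_{y'}\le20s\}}\,d\nu(y').
\]
By monotonicity, $\int_{r_{y'}/20}^{8r}W(y',40s)\frac{ds}s\le\delta\log8$. By Fubini's theorem, the left side of \eqref{e:NV} is at most $C\delta\tau^p$ for $\tau\le4t$. We fix $\delta$ with $C\delta\le\delta_0$ and apply the Reifenberg theorem in $B_{4t}(x)$. This completes the induction and proves \eqref{e:packing}.

If $r_y=\eps$, one ball of radius $\eps$ covers $B_{r_y/2}(y)$. Otherwise $\Theta(y,r_y/2)\le E-\delta$. By Lemma \ref{l:planes}(b), $Y\cap B_{r_y/2}(y)$ is then the union of $C(d)\rho^{1-p}$ pieces of size $\rho r_y$ and level $E$, and of $C(\delta')$ pieces of size $10^{-5}\delta'r_y$ and level $E-\delta'$. A piece of size less than $\eps$ needs only one ball. We fix $\rho\le\frac15$ with $C(d)C_3\rho\le\frac12$, and \eqref{e:packing} yields
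\[
\mathcal C(E)\le C+\tfrac12\mathcal C(E)+C\,\mathcal C(E-\delta').
\]
Since $\Theta$ is bounded and $\mathcal C(E)=0$ for $E<0$, every set $\cS_0\cap B_r(x)$ with $r\geq\eps$ is covered by $C(r/\eps)^p$ balls of radius $\eps$.

In particular $\nu=\mathcal H^p|_{\cS_0}$ satisfies $\nu(B_r(x))\le Cr^p$. By Lemma \ref{l:planes}(a) and Fubini's theorem,
\[
\int\!\!\int_0^{r}D_\nu(y,s)\frac{ds}s\,d\nu(y)\le C\int\!\!\int_0^rW(y,s)\frac{ds}s\,d\nu(y)<\infty.
\]
A set of finite $\mathcal H^p$ measure for which the inner integral on the left is finite almost everywhere is $p$-rectifiable \cite{AT}. Thus $\cS$ is $(d-2)$-finite near each of its points, and Theorem \ref{t:linear} is proved.\qed

\section{Proof of Theorem \ref{t:membranes}}\label{s:membranes}

In case (i), $w=u_1-u_2$ solves the thin obstacle problem with $A=\int_0^1D^2F_1(\nabla u_2+t\nabla w)\,dt$. Interior Schauder estimates, applied to $u_i$ minus an affine function, give $|D^2u_i|\le Cx_d^{\alpha-1}$ in every smaller half-ball. So Theorem \ref{t:linear} applies. From now on we assume (ii).

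\subsection{Comparison with analytic solutions}

Let $x\in\cS$. Since $g\ge0$, we have $\nabla'u_1(x)=\nabla'u_2(x)$. We normalize $u_i$ at $x$ by passing to
\[
u_i(x+Ty)-u_i(x)-\nabla u_i(x)\cdot Ty,
\]
where $T$ is given by \eqref{e:T} with $a=D^2F_i(\nabla u_i(x))$. We also multiply its equation by $a_{dd}$. By \eqref{e:compat}, the two maps $T$ have the same restriction $T_x$ to $\R^n$. So $g$ and $\mu_i$ are simply composed with $x+T_x\,\cdot$, and \eqref{e:compat} is preserved. Each membrane now solves an equation of the form
\begin{equation}\label{e:normal}
\diverg\big(\nabla u+b(\nabla u)\big)=b_0(y,u,\nabla u),\qquad b(0)=0,\quad Db(0)=0,
\end{equation}
and its flux is $-e_d\cdot(\nabla u+b(\nabla u))$. After rescaling by a small $r$, the functions $b(\xi)$ and $b_0(y,s,\xi)$ are holomorphic and bounded for $|\xi|<c$ and $|y|,|s|<10$. Moreover
\begin{equation}\label{e:small}
\|u\|_{C^{1,\alpha}(B_4^+)}+\sup|b_0|\le\eps\qquad\text{for any }\eps\ge Cr^\alpha.
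\end{equation}
All constants are locally uniform in $x\in\cS$.

Below, solutions of \eqref{e:normal} may be complex valued. We call a solution \emph{free} in a half-ball if its flux vanishes there. Free solutions are analytic up to the flat boundary \cite[Chapter 6]{Mo}. Precisely, if $\eps$ is small, $h$ is free in $B_\rho^+(y_0)$ and $\|h\|_{C^{1,\beta}}\le\eps$, then
\begin{equation}\label{e:morrey}
\text{$h$ is holomorphic in $\{y\in\C^d:|y-y_0|<c\rho\}$, with $|h|+|\nabla h|\le C\eps$.}
\end{equation}

The first lemma removes a part $\nu$ of the flux of $u$. We write $\mathcal P\nu=\int_{\R^n}\Gamma(\cdot,y)\nu(y)\,dy$.

\begin{lemma}\label{l:remove}
Assume \eqref{e:small} with $\eps$ small. For each $\nu$ supported in $B_1'$ with $\|\nu\|_{C^\beta}\le\eps$, there is a solution $h[\nu]$ of \eqref{e:normal} in $B_2^+$ whose flux is the flux of $u$ minus $\nu$. It depends holomorphically on $\nu$, is real for real $\nu$, and satisfies $\|h[\nu]-u\|_{C^{1,\beta}}\le C\|\nu\|_{C^\beta}$. For $\rho\le2$,
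\begin{align*}
\|h[\tilde\nu]-h[\nu]\|_{W^{1,1}(B_\rho^+)}&\le C\rho\,\|\nu-\tilde\nu\|_{L^1},\\
\|h[\tilde\nu]-h[\nu]-\mathcal P(\nu-\tilde\nu)\|_{W^{1,1}(B_\rho^+)}&\le C\eps\rho\,\|\nu-\tilde\nu\|_{L^1}.
\end{align*}
\end{lemma}

\begin{proof}
Let $\chi$ be a cutoff equal to $1$ on $B_2$ and supported in $B_3$. We set $h=u-w$ and solve
\[
w=\mathcal P\nu-\int_{\R^d_+}\big(\nabla_y\Gamma(\cdot,y)\cdot e+\Gamma(\cdot,y)e_0\big)\,dy,
\]
where $e=\chi\,(b(\nabla u)-b(\nabla h))$ and $e_0=\chi\,(b_0(y,u,\nabla u)-b_0(y,h,\nabla h))$. By Schauder estimates, the integral term is $C\eps$-Lipschitz in $w$ on a ball of radius $C\eps$ in $C^{1,\beta}(B_3^+)$. The contraction principle gives $h[\nu]$ and its first properties.

Let $\|w\|_*$ be the norm of $|w|+|\nabla w|$ in the weak space $L^{d/(d-1),\infty}(B_3^+)$. By the Calder\'on--Zygmund theorem and interpolation, the integral term is also $C\eps$-Lipschitz for $\|\cdot\|_*$. The two estimates follow, because $\|\mathcal P\nu\|_*\le C\|\nu\|_{L^1}$ and $\|w\|_{W^{1,1}(B_\rho^+)}\le C\rho\|w\|_*$.
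\end{proof}

The second lemma says that, along real directions, almost no radius is lost in \eqref{e:morrey}. It is proved in the appendix.

\begin{lemma}\label{l:radius}
There is $N_0$ with the following property. Let $0<\eta\le\frac12$ and $\sup|b_0|\le\eps\le\eta^{N_0}$. Let $h,\tilde h$ be free in $B=B_\rho^+(y_0)\subset B_2^+$, with $C^{1,\beta}$ norms at most $\eps$. Let $H$ be harmonic with zero flux in $B$, and let $v=h-\tilde h-H$. Then, for each $\omega\in\partial B_1'$, these functions extend holomorphically to the disc $\{y_0+t\omega:t\in\C,\ |t|<(1-\eta)\rho\}$. On this disc $|h|\le1$ and
\begin{align}
|h-\tilde h|&\le\eta^{-N_0}\rho^{-d}\|h-\tilde h\|_{W^{1,1}(B)},\label{e:rad1}\\
|v-v(y_0)|&\le\eta^{-N_0}\rho^{1-d}\big(\|\nabla v\|_{L^1(B)}+\eps\|h-\tilde h\|_{W^{1,1}(B)}\big).\label{e:rad2}
\end{align}
\end{lemma}

We write $h_i[\nu]$ for the solutions associated with $u_i$, and we set
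\[
\cM(r)=\int_{B_r'}(g+\mu).
\]
Let $\mathcal Z\subset\cS$ be the set of points $x$ such that $\int_{B_r'(x)}(g+\mu)=O(r^m)$ for every $m$.

\subsection{Infinite order implies exponential decay}\label{ss:gevrey}

\begin{proposition}\label{p:gevrey}
Normalize at a point of $\mathcal Z$. Then $\cM(r)\le\exp(-r^{-\gamma})$ for $r\le r_0$, where $\gamma,r_0>0$ are locally uniform in $B_1'$. In particular $\mathcal Z$ is relatively closed.
\end{proposition}

\begin{proof}
Rescale by $r$. Let $m$ be a large even integer, $\eta=1/m$ and $\rho_j=(1-\eta)^j$. Let $0\le\zeta_j\le1$ be a cutoff equal to $1$ on $B_{\rho_{j+1}}$ and supported in $B_{\rho_j}$. Since $\mu_i(0)=0$,
\begin{equation}\label{e:cut}
\|\zeta_j\mu_i\|_{C^\beta}\le C\eta^{-1}r^\alpha\rho_j^\beta.
\end{equation}
We use the two lemmas with $\eps=Cmr^\alpha$, and we assume that this is smaller than a large negative power of $m$. The solution $h_{i,j}=h_i[\zeta_j\mu_i]$ is free in $B_{\rho_{j+1}}^+$. Let
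\[
f_j(t)=\fint_{\partial B_1'}(h_{1,j}-h_{2,j})(t\omega)\,d\omega=\sum_lc_{l,j}t^l,\qquad q_j=\int(\zeta_j-\zeta_{j+1})\mu\ge0.
\]
By the lemmas and \eqref{e:compat}, for $|t|<\rho_{j+3}$ we have
\begin{equation}\label{e:crude}
|f_j(t)|\le2,\qquad|f_{j+1}(t)-f_j(t)|\le m^C\rho_j^{-d}q_j.
\end{equation}

We claim that $c_{l,j}\to0$ as $j\to\infty$, for $l\le m$. The numbers $q_j$ decay faster than any power of $\rho_j$. By \eqref{e:crude}, $c_{l,j}$ converges equally fast to a limit $c_l$. Also $|f_j(t)-\sum_{l\le m}c_{l,j}t^l|\le C_mt^{m+1}$ for $0<t<\rho_{j+4}$, uniformly in $j$. By Lemma \ref{l:remove} and the trace inequality, $\int_0^{\rho_{j+4}}|f_j|t^{n-1}dt\le C\cM(\rho_j)$. Hence $\int_0^{\rho}|\sum_{l\le m}c_lt^l|\,t^{n-1}dt=O(\rho^{m+n+1})$, and the claim follows.

Next apply \eqref{e:rad2} in $B_{\rho_{j+2}}^+$ to $h_{i,j+1}-h_{i,j}-\mathcal P((\zeta_j-\zeta_{j+1})\mu_i)$. By Cauchy's estimate and \eqref{e:gamma},
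\[
\Big|c_{m,j+1}-c_{m,j}-\gamma_m\int(\zeta_j-\zeta_{j+1})\mu\,|y|^{2-d-m}\Big|\le m^C\eps\,\rho_{j+3}^{2-d-m}q_j.
\]
Since $(\rho_j/\rho_{j+3})^m\le C$, the right side is at most half of the integral term. Summing over $j$ and using the claim, we get
\[
\int\zeta_0\,\mu\,|y|^{2-d-m}\le2\gamma_m^{-1}|c_{m,0}|\le m^C.
\]

Let $j$ be the first index with $\rho_j\le\frac12$. Summing \eqref{e:crude} over the later indices gives $|c_{l,j}|\le m^C2^{l-m}$ for $l\le m-2$. Also $|c_{l,j}|\le2(5/2)^l$ for all $l$. So $|f_j|\le m^C2^{-m}$ on $[0,\frac15]$. Since $\int\zeta_j\mu\le m^C2^{-m}$, Lemma \ref{l:remove} gives $\cM(\frac15)\le m^C2^{-m}$ for the rescaled solution. We conclude by taking for $m$ a small power of $1/r$.
\end{proof}

\subsection{Exponential decay implies vanishing}

\begin{proposition}\label{p:open}
Normalize at a point of $\mathcal Z$. Then $\cM(r)=0$ for some $r>0$.
\end{proposition}

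In a half-plane, a harmonic function $w$ with flux $\nu$ defines a holomorphic function with boundary values $w+\ii\int\nu$. The next lemma, proved in the appendix, is a substitute for this fact. For $0<\sigma\le\sigma_0$ we write
\[
t(z)=e^{\sigma(z-1)},\qquad\mathcal Iw(x)=\int_{B'_{t(x)}}w\quad\text{for real }x.
\]

\begin{lemma}\label{l:herglotz}
Let $c_0,\vartheta>0$. If $\delta$ and $\eps$ are small in terms of $d,\sigma_0,c_0,\vartheta$, the following holds. Let $A=A^t$, $\mathbf b$, $\mathbf c$ be real coefficients on $B_2^+$. Assume that they are holomorphic, with $|A-I|+|\mathbf b|+|\mathbf c|\le\eps$, in the complex balls of radius $c_0\sigma$ centered on $\partial B'_{t(0)}$.

Then there is a linear map $w\mapsto\mathcal Tw$, defined on the $C^1$ solutions of $\diverg(A\nabla w)=\mathbf b\cdot\nabla w+\mathbf cw$, such that $\mathcal Tw$ is holomorphic in $\{|z|<2\delta,\ \im z>0\}$ and continuous up to $(-2\delta,2\delta)$. If $\nu$ is the flux of $w$, then
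\begin{gather*}
|\mathcal Tw(z)|\le\frac{C_\delta\,\sigma^{-C}}{\im z}\big(\|w\|_{W^{1,1}(B_2^+)}+\|\nu\|_{L^1(B_2')}\big),\\
\mathcal Tw(x)=(\mathcal Iw)'(x)+\int_{B'_{t(x)}}\chi(y)\nu(y)R(y,x)\,dy\qquad\text{for real }|x|<2\delta.
\end{gather*}
Here $\chi\ge0$ is a radial cutoff, independent of the coefficients and equal to $1$ for $t(-2\delta)\le|y|\le t(2\delta)$. The kernel satisfies $|R-\ii\sigma e^{-\sigma}|\le\vartheta\sigma e^{-\sigma}$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{p:open}]
Suppose that $\cM(r)>0$ for all $r>0$.

\emph{Step 1. Choice of the scales.} By Proposition \ref{p:gevrey}, the continuous function $Y(s)=(-\log\cM(e^s))^{1/2}$ satisfies $Y(s)\ge e^{-\gamma s/2}$ for $s\le\log r_0$. Let $\ell_j$ be the minimum of $s+2^{-j}Y(s)$ on this half-line. Let $s_j$ be a minimum point and $\sigma_j=2^{-j}Y(s_j)$. Then $\ell_j\to-\infty$ and $\ell_j\ge-C_0j$ for some $C_0$. Using $s_j$ and $s_{j+1}$ as competitors, we find
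\[
\sigma_j/2\le\ell_j-\ell_{j+1}\le\sigma_{j+1}.
\]
Therefore $\sigma_j\le\sigma_0:=4C_0$ infinitely often, $\sum\sigma_j=\infty$, and $\sigma_{j+1}\ge\sigma_j/2$. It follows that $2^{-j/2}\le\sigma_j\le\sigma_0$ for infinitely many $j$. Indeed, if $\sigma_j\le\sigma_0$ for all large $j$, we use the divergence of the series. Otherwise we take indices with $\sigma_{j-1}>\sigma_0\ge\sigma_j$.

Along these indices set $\sigma=\sigma_j$ and $k=Y(s_j)^2\to\infty$. Then $\sigma\ge k^{-1/2}$ and $e^{\ell_j}\ge k^{-1/\gamma}$. By minimality, $Y(s_j+\sigma x)\ge\sqrt k\,(1-x)$ for $x\le1$. We write $a\lesssim b$ if $a\le k^Cb$ for large $k$, where $C$ may depend on the parameters fixed below. Rescale by $e^{\ell_j}$. Then \eqref{e:small} holds with $\eps\to0$ and $\eps\gtrsim1$, and
\begin{equation}\label{e:touch}
\cM(t(x))\lesssim e^{k\psi(x)}\quad\text{for }x\le1,\qquad\cM(t(0))\gtrsim e^{-k},\qquad\text{where }\psi(x)=-(1-x)^2.
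\end{equation}
We will improve the upper bound at $x=0$ by an exponential factor.

\emph{Step 2. Comparison solutions.} Let $\eta$ be small and $L$ large; both will be fixed independently of $k$. For $-2L\le x\le\frac45$, let $0\le\zeta_x\le1$ be a cutoff equal to $1$ on $B_{t(x)}$ and supported in $B_{t(x+\eta)}$. We have $\|\zeta_x\mu_i\|_{C^\alpha}\lesssim1$. By \eqref{e:compat}, \eqref{e:touch} and interpolation, there is $\kappa=\kappa(d,\alpha)>0$ such that
\begin{equation}\label{e:nu}
\|\zeta_x\mu_i\|_{L^1}\lesssim e^{k\psi(x+\eta)},\qquad\|\zeta_x\mu_i\|_{C^\beta}\lesssim e^{\kappa k\psi(x+\eta)}.
\end{equation}
So $h_{i,x}=h_i[\zeta_x\mu_i]$ is defined for large $k$, and it is free in $B^+_{t(x)}$.

Let $D_x=\{|z|<3L,\ \re z<x-\eta\}$. If $h$ is free in $B^+_{t(x)}$ and has norm $O(\eps)$, then $z\mapsto h(t(z)\omega)$ extends to $D_x$. To see this, let $\theta=\min\{1,N_1\sigma\}$ with $N_1=CL^2/\eta$. We apply Lemma \ref{l:radius} in the half-ball with center $(1-\theta)t(x)\omega$ and radius $\theta t(x)$. It suffices to check that
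\[
\big|1+\theta^{-1}(e^{\sigma(z-x)}-1)\big|\le1-\eta/(2N_1)\qquad\text{on }D_x.
\]
If $\theta=1$, the left side is at most $e^{-\eta/N_1}$. If $\theta<1$, it is at most $1-\eta/N_1+O(L^2/N_1^2)$ by Taylor's formula.

Integrating in $\omega$ and then in $z$, we see that $f_x=\mathcal I(h_{1,x}-h_{2,x})$ extends holomorphically to $D_x$. By Lemma \ref{l:remove}, \eqref{e:rad1} and \eqref{e:touch},
\begin{equation}\label{e:f}
\begin{gathered}
|f_x|\lesssim1\ \text{ on }D_x,\qquad|f_x|\lesssim e^{k\psi(x+\eta)}\ \text{ on }D_x\cap\R,\\
|f_x-f_{x'}|\lesssim e^{k\psi(x+\eta)}\ \text{ on }D_{x'}\quad\text{for }x'\le x.
\end{gathered}
\end{equation}

\emph{Step 3. The bound off the real axis.} We claim that, with an absolute constant $C_*$,
\begin{equation}\label{e:PL}
|f_x'(z)|\lesssim e^{k(\psi(\re z)+C_*\eta+C_*/L)}\qquad\text{for }|z|\le\tfrac14,\quad x=\re z+2\eta.
\end{equation}
Let $s\mapsto a(s-x_1)$ be the tangent line to $\psi$ at $\re z$. It lies above $\psi$, and $1\le a\le3$, $0<x_1\le\frac34$. Take a smooth partition of unity $\chi_j$ on $\R$, with $\chi_j$ supported in $((j-3)\eta,(j-1)\eta)$. On the square $\{x_1-L\le\re\xi\le x_1,\ 0\le\im\xi\le L\}$ define
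\[
\phi(\xi)=e^{-ka(\xi-x_1)}\sum_j\chi_j(\re\xi)f_{j\eta}(\xi).
\]
By \eqref{e:f}, $|\bar\partial\phi|\lesssim e^{12k\eta}$ and $|\phi|\lesssim e^{3kL}$ in the square. Also $|\phi|\lesssim e^{12k\eta}$ on the two sides that meet at $x_1$. Seen from a point within distance $2$ of this corner, the other two sides have harmonic measure at most $C/L^2$. We subtract from $\phi$ the Cauchy transform of $\bar\partial\phi$ and apply the two-constants theorem. This gives $|\phi|\lesssim e^{Ck(\eta+1/L)}$ at such points. Using \eqref{e:f} again, together with $f_x(\bar\xi)=\overline{f_x(\xi)}$, we bound $f_x$ on the disc $|\xi-z|\le\eta/2$. Cauchy's estimate then gives \eqref{e:PL}.

\emph{Step 4. Linearization.} Fix $x_*\in(0,\frac1{10})$ such that $(1+\kappa)\psi(2x_*)\le-1-4x_*$, and set $\mathcal E=e^{-k(1+4x_*)}$. We assume $\eta\le x_*$. Given $\nu$, let
\[
h^\lambda=h_i[\zeta_{x_*}\mu_i-\lambda\nu],\qquad\mathcal L_i\nu=\partial_\lambda h^\lambda|_{\lambda=0}.
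\]
The map $\mathcal L_i$ is linear, and $\|\mathcal L_i\nu\|_{W^{1,1}(B_2^+)}\le C\|\nu\|_{L^1}$. The function $\mathcal L_i\nu$ has flux $\nu$ and solves the linearization of \eqref{e:normal} at $h_{i,x_*}$.

Take $\nu=(\zeta_{x_*}-\zeta_x)\mu_i$ with $x\le x_*$. We allow $x=-\infty$, with $\zeta_{-\infty}=0$ and $h_{i,-\infty}=u_i$. By \eqref{e:nu}, $h^\lambda$ is defined for $|\lambda|\le\Lambda$, where $\Lambda\gtrsim e^{-\kappa k\psi(2x_*)}$. Cauchy's formula gives
\[
\varrho_{i,x}:=h_{i,x}-h_{i,x_*}-\mathcal L_i\nu=\frac1{2\pi\ii}\oint_{|\lambda|=\Lambda}\frac{h^\lambda-h^0}{\lambda^2(\lambda-1)}\,d\lambda.
\]
By Lemma \ref{l:remove}, $\|h^\lambda-h^0\|_{W^{1,1}}\lesssim\Lambda e^{k\psi(2x_*)}$. For finite $x$ all the $h^\lambda$ are free in $B^+_{t(x)}$, so Step 2 applies to them. We obtain
\begin{equation}\label{e:remainder}
\|\varrho_{i,-\infty}\|_{W^{1,1}(B_2^+)}\lesssim\mathcal E,\qquad|(\mathcal I\varrho_{i,x})'|\lesssim\mathcal E\ \text{ on }D_x.
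\end{equation}

\emph{Step 5. Conclusion.} By \eqref{e:morrey}, both linearized equations satisfy the assumptions of Lemma \ref{l:herglotz}, with $c_0$ depending on $x_*$ and $\sigma_0$. We take $\vartheta=1/(4K)$ and fix $\delta\le x_*/4$ as in that lemma. Then we fix $\eta\le\delta^2/16$ and $L$ so that the errors of order $\eta+1/L$ in the exponents below are at most $\delta^2/4$. Define
\[
\mathcal F=f_{x_*}'+\mathcal T_1\mathcal L_1(\zeta_{x_*}\mu_1)-\mathcal T_2\mathcal L_2(\zeta_{x_*}\mu_2).
\]

Let $|z|=\delta$, $\im z>0$ and $x=\re z+2\eta$. The function $\nu$ of Step 4 vanishes on $B'_{t(x)}$. Hence $\mathcal T_i\mathcal L_i\nu=(\mathcal I\mathcal L_i\nu)'$ on $(-2\delta,x-\eta)$, and by analytic continuation also at $z$. Therefore, at $z$,
\[
\mathcal F=f_x'-\big(\mathcal I(\varrho_{1,x}-\varrho_{2,x})\big)'+\mathcal T_1\mathcal L_1(\zeta_x\mu_1)-\mathcal T_2\mathcal L_2(\zeta_x\mu_2).
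\]
By \eqref{e:nu}, \eqref{e:PL} and \eqref{e:remainder},
\[
\im z\,|\mathcal F(z)|\lesssim e^{k(\psi(\re z)+\delta^2/4)}+\mathcal E.
\]
Let $\mathcal W(z)=\exp(k(1-2z+z^2/2))$. Then $|\mathcal W(z)|e^{k\psi(\re z)}=e^{-k|z|^2/2}$, and $|\mathcal W|\mathcal E\le e^{-k\delta}$ for $|z|\le\delta$. On the semicircle, $|\delta^2-z^2|=2\delta\im z$. So Cauchy's theorem gives
\begin{equation}\label{e:contour}
\Big|\int_{-\delta}^\delta(\delta^2-x^2)\,\mathcal W(x)\,\mathcal F(x)\,dx\Big|\lesssim e^{-k\delta^2/4}.
\end{equation}

On the real segment, \eqref{e:remainder} shows that $\mathcal F$ differs by an error of $L^1$ norm $\lesssim\mathcal E$ from
\[
\mathcal F_0(x)=(\mathcal Ig)'(x)+\int_{B'_{t(x)}}\chi\,(\mu_1R_1-\mu_2R_2).
\]
So \eqref{e:contour} also holds for $\mathcal F_0$. By \eqref{e:compat} and the choice of $\vartheta$,
\[
\re\mathcal F_0(x)+\im\mathcal F_0(x)\ge(\mathcal Ig)'(x)+\tfrac12\sigma e^{-\sigma}\int_{B'_{t(x)}}\chi\mu,
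\]
and both terms on the right are nonnegative. We keep only the interval $[-\delta/2,\eta]$ in \eqref{e:contour}, where $\mathcal W\ge e^{k(1-2\eta)}$. This gives
\[
\cM(t(0))-\cM(t(-\delta/2))\lesssim e^{-k(1+\delta^2/8)}.
\]
Since $\cM(t(-\delta/2))\lesssim e^{-k(1+\delta)}$, this contradicts \eqref{e:touch} for large $k$.
\end{proof}

\subsection{Points of finite order}

By Propositions \ref{p:gevrey} and \ref{p:open}, $\mathcal Z$ is open and closed in $B_1'$. So either $\cS=B_1'$ or $\mathcal Z=\emptyset$. In the second case, normalize at a point of $\cS$ and rescale by a small fixed factor. Then \eqref{e:G} holds for
\[
G(x,r)=r^{-n}\int_{B_r'(x)}\Big(\frac gr+\mu\Big).
\]
By Sections \ref{ss:frequency} and \ref{ss:cover}, it remains to prove Lemma \ref{l:approx} for this $G$. Its proof applies as soon as we find, for tame $(x,r)$, a function $U$ satisfying \eqref{e:U}.

Normalize at $x$. Take $\rho_j=2^{-j}$, $\zeta_j$ and $h_{i,j}$ as in Section \ref{ss:gevrey}, now with $\eta=\frac12$. Choose $j$ with $C_1r\le\rho_j<2C_1r$, where $C_1$ is a large constant. Let $w_i$ be $u_i-h_{i,j}$ minus its mean on $B^+_{\rho_j}$, rescaled by $r$. By Lemma \ref{l:remove} and tameness, this mean is $O(G)$ and $\|w_i\|_{W^{1,1}(B_{100}^+)}\le CG$, where $G=G(x,r)$. By \eqref{e:cut}, the gradients of $u_i$ and $h_{i,j}$ are $O(r^\beta)$ in $B^+_{\rho_j}$. So, in $B^+_{100}$,
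\begin{equation}\label{e:wi}
\int(\nabla w_i+e^i)\cdot\nabla\phi+e_0^i\phi=\int(\mu_i)_{x,r}\,\phi,\qquad|e^i|+|e^i_0|\le Cr^\beta\big(|\nabla w_i|+|w_i|+G\big).
\end{equation}

The function $f=g_{x,r}-w_1+w_2$ on $\R^n$ is, up to a constant, the rescaled trace of $h_{1,j}-h_{2,j}$. Let $P_l$ be its homogeneous Taylor component of degree $l$. We write $h_{i,j}$ as a telescoping sum and use Lemma \ref{l:remove} and \eqref{e:rad2} with $H=0$. For $l\ge m+2$, tameness gives
\[
\sup_{\partial B_1'}|P_l|\le C_4^l\,r^{l-1}\Big(1+\sum_{q<j}\rho_q^{1-l}G(x,2\rho_q)\Big)\le C\,(C_4/C_1)^l\,G,
\]
where $C_4$ does not depend on $C_1,m,M$. The even harmonic extension of $P_l$ is $\sum_q(-\Delta')^qP_l\,x_d^{2q}/(2q)!$. On $B_1$ it is bounded by $C(d)^l\sup_{\partial B'_1}|P_l|$. So, for $C_1$ large, $\sum_{l\ge m+2}P_l$ has an even harmonic extension to $B_{100}$ bounded by $CG$. The finitely many remaining terms are controlled by $\|f\|_{L^1(B_1')}\le CG$. Thus $f$ has an even harmonic extension $\hat f$ with $|\hat f|\le CG$ in $B_{100}$.

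Set $U=w_1-w_2+\hat f$. It satisfies the first line of \eqref{e:U} in $B^+_{100}$, with $e=e^1-e^2$ and $e_0=e_0^1-e_0^2$. To get the second line, let $\zeta$ be a cutoff. Testing the equation of $U$ with $\zeta^2U$ produces no boundary term. Testing \eqref{e:wi} with $\zeta^2w_i$ produces a boundary term bounded, thanks to \eqref{e:compat}, by
\[
K\int\mu_{x,r}\,\zeta^2|w_i|=K\int(\nabla U+e)\cdot\nabla(\zeta^2|w_i|)+e_0\zeta^2|w_i|.
\]
For small $r$, Young's inequality shows that $\mathbf w=(U,w_1,w_2)$ satisfies
\[
\int\zeta^2|\nabla\mathbf w|^2\le C\int\big(\zeta^2+|\nabla\zeta|^2\big)\big(|\mathbf w|^2+G^2\big).
\]
By the Sobolev inequality and the usual iteration over radii, $\|\mathbf w\|_{H^1(B_{40}^+)}\le C(\|\mathbf w\|_{L^1(B_{100}^+)}+G)\le CG$. This proves \eqref{e:U}. Each step of the construction is Borel in $x$, so the proof of Theorem \ref{t:membranes} is complete.\qed

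\section{Proof of Theorems \ref{t:two-phase} and \ref{t:one-sided}}

By Schauder estimates and Hopf's lemma, $v_i$ is $C^{1,\alpha}$ up to the graph of $f_i$, and $\partial_dv_i\ne0$ there. Let $\hat v_i=v_i/\lambda_i$, with $\lambda_i=1$ in Theorem \ref{t:one-sided}. Near a point of $\mathcal B$ we define the hodograph transform $u_i$ by
\[
\hat v_i(y',u_i(y))=y_d\qquad\text{for }y_d\ge0.
\]
Then $g=f_1-f_2$. The function
\[
F(\xi)=\frac12\Big(\frac{1+|\xi'|^2}{\xi_d}+\xi_d\Big),\qquad\xi_d>0,
\]
is analytic and $D^2F>0$. If $\partial_d\hat v_i>0$, a direct computation gives
\[
\diverg\big(\nabla F(\nabla u_i)\big)=-\Delta\hat v_i,\qquad-\partial_dF(\nabla u_i)=\tfrac12\big(|\nabla\hat v_i|^2-1\big),
\]
where the right sides are evaluated at $(y',u_i(y))$. Theorem \ref{t:one-sided} now follows from Theorem \ref{t:membranes}(i).

In Theorem \ref{t:two-phase} we have $\partial_d\hat v_2<0$. We take $F_1=F$ and $F_2(\xi)=F(\xi',-\xi_d)$. We have
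\[
\lambda_i\Delta\hat v_i=-2\nabla\lambda_i\cdot\nabla\hat v_i-\hat v_i\Delta\lambda_i,\qquad\nabla\hat v_i=\frac{(-\nabla'u_i,1)}{\partial_du_i}.
\]
So \eqref{e:membranes} holds with analytic $\mathcal R_i$. The fluxes are
\[
\mu_1=\tfrac12\big(|\nabla v_1|^2/\lambda_1^2-1\big)\ge0,\qquad\mu_2=-\tfrac12\big(|\nabla v_2|^2/\lambda_2^2-1\big)\le0.
\]
Thus \eqref{e:sig} holds and $|\mu_1|+|\mu_2|=\mu$. On $\cS$ we have $\nabla'u_1=\nabla'u_2$ and $\partial_du_1=-\partial_du_2$. Since $Q(a)$ does not change when all the entries $a_{jd}$, $j\le n$, change sign, \eqref{e:compat} holds. Hence Theorem \ref{t:membranes}(ii) applies.

Finally, by \cite[Theorem 1.1 and Section 2.3]{DSV1}, the two phases $u^\pm$ of a minimizer satisfy our assumptions near each two-phase point, after a rotation and a dilation. There $\{u=0\}$ is the region between the two graphs, so the branch points are exactly the points of $\mathcal B$.\qed

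\appendix

\section{Holomorphic extension of solutions}

\subsection{Proof of Lemma \ref{l:radius}}

We combine complex scaling, as in \cite{SZ}, with the parameter trick of \cite{An}. Translate $y_0$ to the origin and rescale by $\rho$. Let $\chi,\chi_1$ be radially nonincreasing cutoffs. We take $\chi=1$ on $B_{1-\eta}$ with support in $B_{1-3\eta/4}$, and $\chi_1=1$ on $B_{1-\eta/2}$ with support in $B_{1-\eta/4}$. Fix an integer $q>1+d/2$. By Schauder estimates, $\hat h=\chi_1(h-h(0))$ has $H^q$ norm at most $\eta^{-C}\eps$.

Write the equation of $h-h(0)$ in weak form and multiply its nonlinear terms $b$ and $b_0$ by $\chi_1$. The value of $h$ at the center enters $b_0$ as a parameter. Then $\hat h$ solves the modified equation with a source $\ell_h$. This source is supported in $\{1-\eta/2\le|x|\le1\}$ and has the form $\phi\mapsto\int e\cdot\nabla\phi+e_0\phi$, with $\|(e,e_0)\|_{H^{q-1}}\le\eta^{-C}\eps$.

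For real $\lambda\le0$, the map $X_\lambda(x)=e^{\lambda\chi(x)}x$ is a diffeomorphism equal to the identity outside $B_{1-3\eta/4}$. So $\hat h\circ X_\lambda$ solves a problem of the form
\begin{equation}\label{e:scaled}
\mathcal Q_\lambda(w,\phi)+\mathcal N_\lambda(w,\phi)=\ell_h(\phi),
\end{equation}
where $w,\phi\in H^1(B_2^+)$ vanish on $\partial B_2$. Here $\mathcal Q_\lambda$ is the pull-back of the Dirichlet form and $\mathcal N_\lambda$ that of the nonlinear terms. Both extend holomorphically to the rectangle
\[
\Pi=\{\log(c/2)\le\re\lambda\le0,\ |\im\lambda|\le4\},
\]
where $c$ is the constant of \eqref{e:morrey}.

We invert $\mathcal Q_\lambda$ for $\lambda\in\Pi$. Let $s=\log|x|$, $J=1+\lambda\,\partial_s\chi$ and $\varkappa=(d-2)/2$. Set $V=e^{\varkappa(s+\lambda\chi)}w$ and $\Psi=e^{\varkappa(s+\lambda\chi)}\phi$. In polar coordinates,
\[
\mathcal Q_\lambda(w,\phi)=\iint J^{-1}\partial_sV\,\partial_s\Psi+J\big(\nabla_\omega V\cdot\nabla_\omega\Psi+\varkappa^2V\Psi\big)\,ds\,d\omega.
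\]
We have $\re J\ge1$ and $|J|\le C/\eta$. So for $\Psi=\overline V$ the real part is at least $c\eta^2\|\nabla(e^{\varkappa\lambda\chi}w)\|_{L^2}^2$. By the Lax--Milgram theorem and difference quotients, $\mathcal Q_\lambda$ has an inverse of norm at most $\eta^{-C}$, from sources $(e,e_0)\in H^{q-1}$ supported in $B_1$ to $H^1(B_2^+)\cap H^q(B_{3/2}^+)$.

Since $H^{q-1}$ is an algebra, $\mathcal N_\lambda$ has size and Lipschitz constant at most $\eta^{-C}\eps$ on the relevant ball of this space. For $N_0$ large, the contraction principle gives a unique small solution $w_\lambda$ of \eqref{e:scaled}. It is holomorphic in $\lambda$, and it equals $\hat h\circ X_\lambda$ for real $\lambda$. Thus $w_\lambda((1-\eta)\omega)$ continues $h(e^\lambda(1-\eta)\omega)-h(0)$ to $\Pi$. Near the left side of $\Pi$ it agrees with the extension \eqref{e:morrey}, so it is $2\pi\ii$-periodic. This gives the extension to $|t|<1-\eta$ and the bound on $h$. The same construction without $\mathcal N_\lambda$ applies to $H$.

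Finally we subtract the equations \eqref{e:scaled} for $h$, $\tilde h$ and $H$. The difference $h-\tilde h$ solves a homogeneous linear problem whose coefficients are $\eta^{-C}\eps$-close to those of the Neumann Laplacian in $B^+_{1-\eta/8}$. Local estimates for this problem, and then for $v$, bound all the resulting terms by $L^1$ norms. Scaling back, we obtain \eqref{e:rad2}, first for the values of $t$ that correspond to $\Pi$ and then in the whole disc by the maximum principle. Taking $H=0$ and using the local bound for $|(h-\tilde h)(y_0)|$, we get \eqref{e:rad1}.\qed

\subsection{Proof of Lemma \ref{l:herglotz}}

We construct solutions of the adjoint equation by a convergent progressing wave expansion, following Hamada \cite{Ha} and Wagschal \cite{Wa}. Let
\[
L^*\varphi=\diverg(A\nabla\varphi+\mathbf b\varphi)-\mathbf c\varphi,\qquad B^*\varphi=-e_d\cdot(A\nabla\varphi+\mathbf b\varphi).
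\]
We work near the sphere $\Sigma=\partial B'_{t(0)}$ in the variable $X=y/\sigma$. In this variable all the data are holomorphic and bounded in balls of a fixed radius, uniformly in $\sigma\le\sigma_0$. The local solutions found below agree on overlaps, by uniqueness.

By the Cauchy--Kovalevskaya theorem, there is a solution $\Phi$ of $A\nabla\Phi\cdot\nabla\Phi=0$ such that $t(\Phi)=|y|$ on $\R^n$ and $\im\partial_d\Phi>0$ there. Near $\Sigma$, $|\Phi|$ is comparable to the distance from $\Sigma$ and $\im\Phi$ is comparable to $X_d$. The function $\beta_0=-e_d\cdot A\nabla\Phi$ equals $-\ii e^\sigma(1+O(\eps))$ on $\Sigma$. For holomorphic $f$,
\[
L^*(af(\Phi))=f'(\Phi)\,\mathcal Xa+f(\Phi)L^*a,\qquad B^*(af(\Phi))=f'(\Phi)\beta_0a+f(\Phi)B^*a.
\]
Here $\mathcal X$ is $2A\nabla\Phi\cdot\nabla$ plus a term of order zero, so it is transversal to $\R^n$. Define $a_j$ by
\[
\mathcal Xa_0=0,\quad\mathcal Xa_{j+1}=-L^*a_j,\qquad\text{with}\qquad\beta_0a_0=1,\quad\beta_0a_{j+1}=-B^*a_j\quad\text{on }\R^n.
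\]

We claim that $|a_j|\le C^{j+1}j!$ in a fixed complex neighborhood of $\Sigma$. Straighten the vector field and use an integrating factor. In local coordinates $Z$, the recursion becomes $\partial_{Z_d}a_{j+1}=P_2a_j$, with $a_{j+1}=P_1a_j$ on $\{Z_d=0\}$, where $P_l$ has order $l$. Let $\theta_j=j!\,(r_0-\sum_lZ_l)^{-j-1}$ for a small $r_0$, and let $\ll$ denote majorization of power series. Then $\partial_l\theta_j=\theta_{j+1}$ and $\theta_j\ll r_0\theta_{j+1}$. The coefficients are majorized by $C(2r_0-\sum_lZ_l)^{-1}$, and the product of this function with $\theta_j$ is majorized by $Cr_0^{-1}\theta_j$. So $a_j\ll M\theta_j$ implies $P_2a_j\ll CM\theta_{j+2}$ and $P_1a_j\ll CM\theta_{j+1}$. Hence $a_{j+1}\ll CM\theta_{j+1}$, which proves the claim.

We return to the variable $y$ and set
\[
R(y,\xi)=\sigma\sum_{j\ge0}a_j\,\frac{(\Phi-\xi)^j}{j!}.
\]
For small $\delta$ and $\eps$, the series converges when $|\Phi|,|\xi|\le5\delta$, and $|R-\ii\sigma e^{-\sigma}|\le\vartheta\sigma e^{-\sigma}$. For $\im z<0$ let
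\[
\varphi_z(y)=\int_{4\delta}^{\Phi(y)}\frac{R(y,\xi)}{\xi-z}\,d\xi,
\]
along a path in the closed upper half-plane. This is $\sigma\sum_ja_jf_{j+1}(\Phi)$, where $f_0(\xi)=1/(\xi-z)$ and $f_{j+1}'=f_j$. By construction, $L^*\varphi_z=0$ for $y_d>0$ and $B^*\varphi_z=1/(\Phi-z)$ on $\R^n$.

Let $\chi=\chi_0(|\Phi|)$, where $\chi_0\ge0$ is smooth, equals $1$ on $[0,3\delta]$ and is supported in $[0,4\delta)$. Green's formula gives
\begin{equation}\label{e:green}
\int_{\R^n}\chi\Big(\frac w{\Phi-z}-\nu\varphi_z\Big)=\int_{\R^d_+}\big(wA\nabla\varphi_z+w\varphi_z\mathbf b-\varphi_zA\nabla w\big)\cdot\nabla\chi.
\end{equation}
By Fubini's theorem, the left side equals
\[
\mathcal K(z)=\int_{-4\delta}^{4\delta}\frac{E(x)}{x-z}\,dx,\qquad E(x)=\chi_0(|x|)(\mathcal Iw)'(x)+\int_{B'_{t(x)}}\chi\,\nu\,R(\cdot,x).
\]
On the support of $\nabla\chi$, the path defining $\varphi_z$ can be chosen in $\{3\delta\le|\xi|\le4\delta\}$. So the right side of \eqref{e:green} extends to a holomorphic function $\mathcal K_-$ on the whole disc $|z|<2\delta$, bounded by $C_\delta\sigma^{-C}\|w\|_{W^{1,1}}$. For $\im z>0$ we define
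\[
\mathcal Tw(z)=\frac{\mathcal K(z)-\mathcal K_-(z)}{2\pi\ii}.
\]
Since $E$ is Lipschitz, Plemelj's formula shows that $\mathcal Tw$ is continuous up to $(-2\delta,2\delta)$ and equals $E$ there. The bound on $\mathcal Tw$ follows from $|\mathcal K(z)|\le\|E\|_{L^1}/\im z$ and the trace inequality.\qed

\end{document}
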